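\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}
\newcommand{\normeq}{\trianglelefteq}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\fpr}{{\rm fpr}}
\newcommand{\Lie}{\mathcal{L}_p}

\newtheorem{theorem}{Theorem}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\begin{document}

\title{Class numbers for non-coprime linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be an $n$-dimensional vector space over $\F_q$ and let $G$ be a completely reducible subgroup of $\GL(V)$. The $k(GV)$ theorem states that the affine group $GV$ has at most $|V|$ conjugacy classes if $|G|$ is prime to $q$. The non-coprime $k(GV)$ problem asks if there is an absolute constant $c$ such that $k(GV) \leqs c^n|V|$ for every $G$. We prove that there is. The exponential factor cannot be removed. For all sufficiently large $q$, we also prove that $k(G) \leqs |V|$, and that $k(GV) \leqs |V|$ unless $G$ has a composition factor of Lie type in the defining characteristic.
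\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $V$ be a vector space of dimension $n$ over a finite field $\F_q$ of characteristic $p$, and let $G$ be a subgroup of $\GL(V)$. Write $GV$ for the corresponding affine group and $k(X)$ for the number of conjugacy classes of a finite group $X$. The problem of bounding $k(GV)$ in terms of $|V|$ comes from block theory. Nagao \cite{Nag} reduced Brauer's $k(B)$ conjecture for $p$-soluble groups to the assertion that $k(GV) \leqs |V|$ whenever $p$ does not divide $|G|$. Robinson and Thompson \cite{RT} proved this for large $p$, and the last case was completed by Gluck, Magaard, Riese and Schmid \cite{GMRS}.

If $p$ divides $|G|$, then some hypothesis is needed, since $\GL(V)$ has abelian $p$-subgroups of order $q^{\lfloor n^2/4 \rfloor}$. It is natural to assume that $G$ is completely reducible, or just that $O_p(G)=1$. Even then the coprime bound can fail: the group ${\rm AGL}_2(q)$ has $q^2+q-1$ classes. The \emph{non-coprime $k(GV)$ problem} (see \cite{GT} and \cite[Section 1]{GM}) asks first if there is an absolute constant $c$ such that $k(GV) \leqs c^n|V|$ for every completely reducible group $G$. It then asks when one can take $c=1$.

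Kov\'acs and Robinson \cite{KR} answered the first question for $p$-soluble groups. For arbitrary $G$, the best bound known to us is due to Liebeck and Pyber \cite{LP}, who proved that $k(G) \leqs |V|^{10}$ and thus $k(GV) \leqs |V|^{11}$. Much stronger results are available for particular families. Guralnick and Tiep \cite{GT} treat almost quasisimple groups, Guralnick and Mar\'oti \cite{GM} obtain linear bounds for several classes of primitive and induced modules, and Fulman and Guralnick \cite{FG2} study the affine classical groups. Keller \cite{Kel} has developed methods for imprimitive modules.

Our main result settles the first question.

\begin{theorem}\label{t:main}
There is an absolute constant $c$ with the following property. If $V = \F_q^n$ and $G \leqs \GL(V)$ satisfies $O_p(G)=1$, then
\[
k(GV) \leqs c^n|V|.
\]
The same bound holds for every extension of the module $V$ by $G$, split or not.
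\end{theorem}

The factor $c^n$ is needed for every $q$, even for irreducible groups. Indeed, if $n=2m$ and $G = \GL_2(q) \wr C_m$, then $k(GV) \geqs (q^2+q-1)^m/m$, so $k(GV)/|V|$ grows exponentially with $n$.

Over large fields we can remove this factor in two situations.

\begin{theorem}\label{t:large}
There is an absolute constant $q_0$ such that the following hold whenever $q \geqs q_0$, $V = \F_q^n$ and $G \leqs \GL(V)$ is completely reducible.
\begin{itemize}
\item[{\rm (i)}] We have $k(G) \leqs |V|$.
\item[{\rm (ii)}] If $G$ has no composition factor of Lie type in characteristic $p$, then $k(GV) \leqs |V|$.
\end{itemize}
\end{theorem}

A Singer cycle has $k(G) = |V|-1$ and $k(GV)=|V|$, so there is essentially no room in either bound. The group $\GL_2(q)$ shows that the hypothesis in (ii) cannot be dropped. Part (ii) applies to all $p$-soluble groups, so it extends the theorem of Robinson and Thompson (apart from their explicit bound on $p$).

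We note two consequences.

\begin{corol}\label{c:aff}
A primitive permutation group of affine type and degree $N = p^n$ has at most $N^{1+O(1/\log p)}$ conjugacy classes.
\end{corol}

\begin{corol}\label{c:brauer}
Let $X$ be a finite group with $C_X(O_p(X)) \leqs O_p(X)$, and suppose $O_p(X)$ can be generated by $n$ elements. Then $X$ has at most $(cp)^n$ irreducible $p$-Brauer characters, and at most $p^n$ if $p \geqs q_0$.
\end{corol}

Malle and Robinson \cite{MR} conjecture that a $p$-block has at most $p^s$ irreducible Brauer characters, where $s$ is the sectional rank of a defect group. The groups in Corollary \ref{c:brauer} have a unique $p$-block, and so the conjecture holds for them when $p$ is large.

Our use of fixed point ratios parallels that in Burness's proof \cite{Bur} that a primitive group with a soluble point stabiliser has a base of size at most $5$. Following Liebeck and Shalev \cite{LSh99}, he bounds the probability that $b$ random points do not form a base by a sum of terms $|x^G|\,\fpr(x)^b$ over conjugacy classes, where $\fpr(x)$ is the proportion of points fixed by $x$. The classes are then sorted into families, and the size of each family is balanced against its fixed point ratio. A sum of the same kind controls class numbers. If $x_1, \ldots, x_a$ represent the classes of $G$, then
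\begin{equation}\label{e:sum}
\frac{k(GV)}{|V|} \leqs \sum_{i=1}^{a} \fpr(x_i), \qquad \fpr(x) = \frac{|C_V(x)|}{|V|}.
\end{equation}
We pass to a normal subgroup that resembles a reductive group, and we take the families to be its maximal tori. The key point is that each torus contributes at most $2^n$ to the sum, whatever the value of $q$.

Several other ideas come from earlier work. Multiplying class numbers along a normal series, and reducing to primitive groups, is the method of \cite{KR,LP}. Proposition \ref{p:struct} is an analogue for class numbers of the modular Jordan theorems of Collins \cite{Col} and Larsen and Pink \cite{LaP}. The use of classes fixed by an element to treat imprimitive modules is due to Keller \cite{Kel}, and bounding eigenspaces through generation by conjugates is a standard device (see \cite{GS}).

The proofs depend on the classification of finite simple groups, and we have not computed $c$ or $q_0$. We do not determine all the groups with $k(GV)>|V|$. This part of the problem is left open for small fields, and for groups with a composition factor of Lie type in characteristic $p$.

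\medskip

\noindent \textbf{Notation.} All groups other than algebraic groups are finite, and $K$ is the algebraic closure of $\F_p$. We write $F(X)$, $E(X)$ and $F^*(X)$ for the Fitting subgroup, the layer and the generalised Fitting subgroup of $X$. The letters $C$ and $\e$ denote positive absolute constants (large and small, respectively), whose values may change from one occurrence to the next. Logarithms are taken to the base $2$.

\medskip

\noindent \textbf{Organisation.} Section \ref{s:prel} collects the facts we need on class numbers, permutation groups and simple groups. In Section \ref{s:struct} we construct the normal subgroup mentioned above, and in Section \ref{s:fpr} we estimate its fixed point ratios. These two sections suffice for Theorem \ref{t:main}. The imprimitive and primitive cases of Theorem \ref{t:large} are treated in Sections \ref{s:imp} and \ref{s:prim}, and the proofs are assembled in Section \ref{s:main}.

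\section{Preliminaries}\label{s:prel}

\subsection{Class numbers}

If $Y \normeq X$ and $h \in X$, let $k_h(Y)$ be the number of orbits of $Y$ acting by conjugation on the coset $Yh$. We call these orbits the $Y$-classes in $Yh$.

\begin{lem}\label{l:twist}
Let $Y \normeq X$ and $h \in X$.
\begin{itemize}
\item[{\rm (i)}] The number $k_h(Y)$ is the number of classes of $Y$ fixed by $h$. In particular, $k_h(Y) \leqs k(Y)$, and $k_h(Y) = |C_Y(h)|$ if $Y$ is abelian.
\item[{\rm (ii)}] Let $M \normeq Y$ be normalised by $h$, and let $Mx_1, \ldots, Mx_a$ represent the $Y/M$-classes in $Yh/M$. Then
\[
k_h(Y) \leqs \sum_{i=1}^{a} k_{x_i}(M) \leqs k_h(Y/M) \cdot \max_{x \in Yh} k_x(M).
\]
In particular, $k(Y) \leqs k(Y/M)k(M)$.
\item[{\rm (iii)}] If $Y \neq X$ and $Yh_1, \ldots, Yh_a$ represent the nontrivial classes of $X/Y$, then
\[
k(X) \leqs \frac{1}{2}k(Y) + \frac{3}{2}\sum_{i=1}^{a} k_{h_i}(Y).
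\]
\end{itemize}
\end{lem}

\begin{proof}
For (i), count the commuting pairs in $Y \times Yh$ in two ways. Part (ii) holds because each $Y$-class in $Yh$ meets some $Mx_i$. For (iii), note that $\la h_1 \ra$ has at most $\frac{1}{2}(k(Y)+k_{h_1}(Y))$ orbits on the classes of $Y$, and every class of $X$ outside $Y$ meets some $Yh_i$.
\end{proof}

Taking $M = V$ in (ii) gives \eqref{e:sum}, and this applies equally to non-split extensions.

Let $\kappa(X)$ be the product of the numbers $k(S)$ over the composition factors $S$ of $X$, counted with multiplicity. Then $k(X) \leqs \kappa(X) \leqs |X|$, and $\kappa(X) = \kappa(M)\kappa(X/M)$ for $M \normeq X$. If $Y \leqs X_1 \times \cdots \times X_t$ projects onto a normal subgroup of each $X_i$, then the kernels of the successive projections show that
\begin{equation}\label{e:kappa}
\kappa(Y) \leqs \kappa(X_1) \cdots \kappa(X_t).
\end{equation}

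\subsection{Permutation groups}

\begin{lem}\label{l:perm}
Let $P \leqs S_t$.
\begin{itemize}
\item[{\rm (i)}] We have $\kappa(P) \leqs 16^{t-1}$.
\item[{\rm (ii)}] If $P$ is primitive, then for each $s \geqs 2$ it has at most $C^s$ classes of elements moving exactly $s$ points.
\end{itemize}
\end{lem}

\begin{proof}
We prove (i) by induction on $t$, as in \cite{KR}. The intransitive case follows from \eqref{e:kappa}. If $P$ is imprimitive with $b$ blocks of size $a$, then \eqref{e:kappa} applied to the kernel of the action on blocks gives $\kappa(P) \leqs 16^{b(a-1)}16^{b-1} = 16^{t-1}$. If $P$ is primitive and does not contain $A_t$, then $|P|<4^t$ by \cite{PS}. If $P$ contains $A_t$, then the bound follows from $k(A_t) \leqs 2^t$ (and is clear for $t \leqs 4$).

Part (ii) is clear from cycle types if $P$ contains $A_t$. If every nonidentity element moves at least $t/3$ points, then it follows from (i). By \cite[Theorem 2]{LSa}, in the remaining cases $P \leqs S_m \wr S_r$ with $m \geqs 5$, acting on $r$-tuples of $j$-subsets, where $1 \leqs j \leqs m/2$ and $(j,r) \neq (1,1)$. Here $k(P) \leqs 16^{mr}$ by (i). A nonidentity element moves at least $\binom{m-2}{j-1} \geqs m-2$ points if $r=1$, and at least $2m^{r-1}$ points if $r \geqs 2$. Both numbers are at least $mr/2$, so (ii) holds.
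\end{proof}

\subsection{Simple groups}

Let $\Lie$ be the set of simple groups of Lie type in characteristic $p$ whose order exceeds a fixed absolute constant. We choose the constant so as to exclude the Tits group and the finitely many groups with an exceptional Schur multiplier.

Let $T \in \Lie$ be defined over $\F_{p^f}$, in the usual sense. Its full covering group is $H = \bar{H}_{\sigma}$, where $\bar{H}$ is a simply connected simple algebraic group of rank $r$ and $\sigma$ is a Steinberg endomorphism. We have $|Z(H)| \leqs r+1$. The field automorphism $\phi$ induced by $\lambda \mapsto \lambda^p$ has order at most $3f$, and it generates a subgroup of index at most $6(r+1)$ in ${\rm Out}(T)$ (see \cite[Section 5.1]{KL}). The next two lemmas are standard.

\begin{lem}\label{l:tori}
With the above notation, the following hold.
\begin{itemize}
\item[{\rm (i)}] There is a set of at most $C^r$ abelian $p'$-subgroups of $H$, each of order at most $(2p^f)^r$, such that every semisimple element of $H$ is conjugate into one of them.
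\item[{\rm (ii)}] If $s \in H$ is semisimple, then $C_H(s)$ has at most $C^r$ unipotent classes.
\end{itemize}
In particular, $k(T) \leqs k(H) \leqs (Cp^f)^r$.
\end{lem}

\begin{proof}
In (i) we take the maximal tori of $H$, up to conjugacy. They are parametrised by the $\sigma$-classes of the Weyl group \cite[Section 25]{MT}, and there are at most $C^r$ of these by Lemmas \ref{l:twist}(i) and \ref{l:perm}(i).

For (ii), the group $C_{\bar{H}}(s)$ is connected and reductive of rank $r$, since $\bar{H}$ is simply connected \cite[Section 14]{MT}. By the classification of unipotent classes \cite{LSe}, such a group has at most $C^r$ unipotent classes, and the centraliser of a unipotent element has at most $C^r$ connected components. Now apply the Lang--Steinberg theorem.
\end{proof}

\begin{lem}\label{l:mod}
Let $U$ be a nontrivial irreducible $KH$-module of dimension $d$.
\begin{itemize}
\item[{\rm (i)}] We have $d \geqs r+1$. If $d<\frac{4}{3}(r+1)$, then $H = \SL_d(p^f)$ or ${\rm SU}_d(p^f)$, and $U$ is the natural module twisted by an automorphism.
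\item[{\rm (ii)}] If $U$ is fixed by $\phi^a$ with $a \geqs 1$, then $d \geqs (r+1)^{\lceil f/a \rceil}$. This applies whenever $U$ can be realised over $\F_{p^a}$.
\item[{\rm (iii)}] The stabiliser of $U$ in ${\rm Out}(T)$ has order at most $18d \log d$.
\end{itemize}
\end{lem}

\begin{proof}
See \cite[Section 5.4]{KL} for (i) and for the following facts. By Steinberg's theorem, $U$ is a tensor product of twists $U_i^{\phi^i}$ of restricted modules, indexed by $i \in \mathbb{Z}/f\mathbb{Z}$, and the factors are unique. Moreover, twisting by $\phi$ has the same effect as twisting by the Frobenius automorphism of $K$. If $\phi^a$ fixes $U$, then the set of $i$ with $U_i$ nontrivial is invariant under translation by $a$. It therefore has at least $f/a$ elements, and this gives (ii). It follows that the stabiliser of $U$ in $\la \phi \ra$ has order at most $3\log d$, and (iii) follows.
\end{proof}

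\begin{lem}\label{l:cross}
Let $T \not\in \Lie$ be a nonabelian simple group with a nontrivial irreducible projective representation of dimension $d$ over $K$. Then either $T = A_m$ with $9 \leqs m \leqs d+2$, or $|{\rm Aut}(T)| \leqs 2^{C \log^2 d}$.
\end{lem}

\begin{proof}
Groups of bounded order satisfy the second bound. For alternating groups, see \cite[Proposition 5.3.7]{KL}. Otherwise $T$ is of Lie type, of rank $r$ over a field of order $q'$ prime to $p$. Here $d \geqs \e (q')^{r/2}$ by \cite{LaS}, while $|{\rm Aut}(T)| \leqs (q')^{Cr^2}$.
\end{proof}

\begin{lem}\label{l:alt}
Let $m \geqs 9$ and suppose $x \in S_m$ moves exactly $u>0$ points.
\begin{itemize}
\item[{\rm (i)}] There exists $y \in A_m$ such that $[x,y]$ moves at least $u/2$ points.
\item[{\rm (ii)}] If $x \in A_m$, then $A_m$ is generated by at most $Cm/u$ conjugates of $x$.
\end{itemize}
\end{lem}

\begin{proof}
If $x$ moves $\alpha$ and $y \in A_m$ is chosen at random, then $x^y$ and $x$ agree at $\alpha$ with probability $u/(m(m-1)) \leqs 1/2$. This gives (i).

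For (ii) we may assume $m$ is large. The centraliser of $x$ has order at most $(m-u)!\,u^{u/2}$, so $|x^{A_m}| \geqs \frac{1}{2}(\sqrt{m}/3)^u \geqs m^{u/4}$. By \cite[Theorem 1.1]{LSh01}, every element of a nonabelian simple group $T$ is a product of at most $C\log|T|/\log|x^T|$ conjugates of any $x \neq 1$. The result follows since $A_m$ is $2$-generated.
\end{proof}

\section{Normal structure}\label{s:struct}

We say that a group $N$ is of \emph{reductive type} if $O_p(N)=1$ and $N/Z(N)$ is a direct product (possibly trivial) of groups in $\Lie$. In this case $Z(N)$ is a $p'$-group, and $N$ is the central product of $Z(N)$ and its components. The aim of this section is to prove the following.

\begin{prop}\label{p:struct}
Let $B \normeq X \leqs \GL_n(q)$ with $O_p(B)=1$. Then $B$ has a subgroup $N$ of reductive type such that $N \normeq X$ and $\kappa(B/N) \leqs C^n$.
\end{prop}

Call a finite subgroup $L$ of $\GL_d(K)$ \emph{weakly primitive} if, for each characteristic subgroup $M$ of $L$, the space $K^d$ is a direct sum of isomorphic irreducible $M$-modules. By Clifford's theorem, primitive irreducible groups have this property. For such a group $L$ we set $Z = Z(L)$, and we write $E_1, \ldots, E_b$ for the components and $T_j = E_j/Z(E_j)$. Let $D(L)$ be the product of $Z$ and the components with $T_j \in \Lie$. We call $E_j$ \emph{alternating} if $T_j = A_{m_j}$ with $m_j \geqs 9$.

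\begin{lem}\label{l:wp}
Let $L \leqs \GL_d(K)$ be weakly primitive, with $d \geqs 2$.
\begin{itemize}
\item[{\rm (i)}] The group $Z$ consists of scalars and $C_L(F^*(L)) = Z$. Each nonidentity element of $F(L)$ has a fixed space of dimension at most $d/2$.
\item[{\rm (ii)}] For each $j$, the space $K^d$ is a sum of copies of a nontrivial irreducible $E_j$-module $U_j$. If $d_j = \dim U_j$, then $d_1 \cdots d_b$ divides $d$.
\item[{\rm (iii)}] We have
\[
\kappa(L/D(L)) \leqs 2^{C\log^2 d} \prod_{E_j \text{ alternating}} 2^{m_j} \leqs C^d.
\]
\end{itemize}
\end{lem}

\begin{proof}
Every characteristic abelian subgroup of $L$ consists of scalars. So $C_L(F^*(L)) = Z(F^*(L)) = Z$, and $F = F(L)$ has centre $Z$. Moreover, $F$ has class at most $2$, since otherwise the penultimate nontrivial term of its lower central series would be abelian and noncentral. Each $g \in F \setminus Z$ is therefore conjugate to $\lambda g$ for some scalar $\lambda \neq 1$, and (i) follows. Part (ii) holds because the irreducible modules of the central product $E(L)$ are tensor products. In particular, $b \leqs \log d$.

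Now $F$ acts on the matrix algebra by conjugation. Its elements are eigenvectors for this action, and different cosets of $Z$ give different characters. Hence $|F:Z| \leqs d^2$, and $F$ is generated by $Z$ and at most $2\log d$ further elements. Each of these has at most $d^3$ conjugates in $L$, because a coset of $Z$ contains at most $d$ elements with a given determinant. Let $L_1$ be the group of elements that centralise $F$ and normalise every $E_j$. We deduce that
\[
|L:L_1| \leqs d^{6\log d} \cdot b! \leqs 2^{7\log^2 d}.
\]

By (i), $L_1/ZE(L)$ embeds in $O_1 \times \cdots \times O_b$, where $O_j$ is the group of outer automorphisms of $T_j$ induced by $L_1$. By (ii), $O_j$ fixes $U_j$. If $T_j \in \Lie$, then $|O_j| \leqs 18d_j\log d_j$ by Lemma \ref{l:mod}(iii). If $E_j$ is alternating, then $|O_j|\,k(T_j) \leqs 2^{m_j+1}$. In the remaining cases, $|O_j|\,k(T_j) \leqs 2^{C\log^2 d_j}$ by Lemma \ref{l:cross}. Since $\sum_j \log^2 d_j \leqs \log^2 d$, the first inequality in (iii) follows. The second holds because $m_j \leqs 2d_j$ and $\sum_j d_j \leqs d$.
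\end{proof}

\begin{proof}[Proof of Proposition \ref{p:struct}]
Let $W$ be the direct sum of the composition factors of $K^n$ as a $KX$-module. The kernel of $X$ on $W$ is a normal $p$-subgroup, so $B$ acts faithfully on $W$. Every irreducible module is induced from a primitive module of a subgroup. So we can write $W = W_1 \oplus \cdots \oplus W_t$, where $X$ permutes the summands and the stabiliser of $W_i$ induces a primitive irreducible group $L_i$ on $W_i$.

Let $B_0$ be the subgroup of $B$ fixing every $W_i$, and let $N$ be the group of elements of $B_0$ that act on each $W_i$ as an element of $D(L_i)$. Both groups are normal in $X$. Lemma \ref{l:perm}(i) gives $\kappa(B/B_0) \leqs 16^n$. By \eqref{e:kappa} and Lemma \ref{l:wp}(iii),
\[
\kappa(B_0/N) \leqs \prod_{i=1}^{t} \kappa(L_i/D(L_i)) \leqs C^n.
\]

Let $A$ be the group of elements of $N$ that are scalar on each $W_i$, so $A \leqs Z(N)$. Then $N/A$ embeds in $\prod_i D(L_i)/Z(L_i)$, and it projects onto a normal subgroup of each factor. Thus $N/A$ is a subdirect product of groups in $\Lie$, and hence it is a direct product of such groups. It follows that $A = Z(N)$ and $N$ is of reductive type.
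\end{proof}

\section{Fixed point ratios}\label{s:fpr}

We now estimate the sum in \eqref{e:sum} for groups of reductive type.

\begin{prop}\label{p:fpr}
Let $V = \F_q^n$ and let $N \leqs \GL(V)$ be of reductive type, with class representatives $x_1, \ldots, x_a$. Then
\[
\sum_{i=1}^{a} \fpr(x_i) \leqs C^n \quad \text{and} \quad \kappa(N) \leqs C^n|V|.
\]
\end{prop}

The abelian case is the essential one.

\begin{lem}\label{l:ab}
If $S \leqs \GL(V)$ is an abelian $p'$-group, then $\sum_{x \in S} \fpr(x) \leqs 2^n$.
\end{lem}

\begin{proof}
Write $V = V_1 \oplus \cdots \oplus V_t$ with each $V_i$ irreducible. By Schur's lemma, $S$ induces a group of order less than $|V_i|$ on $V_i$, and $C_{V_i}(x)$ is $0$ or $V_i$ for each $x \in S$. So $C_V(x) = V_I := \bigoplus_{i \in I} V_i$ for some $I \subseteq \{1, \ldots, t\}$. At most $\prod_{i \not\in I}|V_i| = |V|/|V_I|$ elements of $S$ centralise $V_I$, so each subset $I$ contributes at most $1$ to the sum.
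\end{proof}

\begin{proof}[Proof of Proposition \ref{p:fpr}]
Let $A = Z(N)$, and let $H_1, \ldots, H_b$ be the full covering groups of the components of $N$, with ranks $r_1, \ldots, r_b$. There is a surjection
\[
\tilde{N} = A \times H_1 \times \cdots \times H_b \to N.
\]
Its kernel is central and meets $A$ trivially, so it has order at most $\prod_j (r_j+1) \leqs 2^R$, where $R = \sum_j r_j$.

We claim that $R \leqs n$. Each $H_j$ acts nontrivially on some composition factor of $V \otimes K$. Such a factor is a tensor product, so by Lemma \ref{l:mod}(i) its dimension is at least $\prod (r_j+1) > \sum r_j$, where $j$ runs over the indices for which $H_j$ acts nontrivially on it. The claim follows.

By Lemma \ref{l:tori}, there are at most $C^R$ groups $S = A \times S_1 \times \cdots \times S_b$, with $S_j$ an abelian $p'$-subgroup of $H_j$, such that each class of $\tilde{N}$ contains an element whose semisimple part $s$ lies in one of them. Each $s$ arises in this way from at most $C^R$ classes, and an element with semisimple part $s$ has fixed point ratio at most $\fpr(s)$. Applying Lemma \ref{l:ab} to the image of $S$ in $\GL(V)$, we get
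\begin{equation}\label{e:tilde}
\sum_{x} \fpr(x) \leqs C^R \sum_{S} \sum_{s \in S} \fpr(s) \leqs C^{2R} \cdot 2^R \cdot 2^n,
\end{equation}
where $x$ runs over a set of class representatives of $\tilde{N}$. This proves the first bound. Every term on the left of \eqref{e:tilde} is at least $|V|^{-1}$, so $\kappa(N) \leqs k(\tilde{N}) \leqs C^n|V|$.
\end{proof}

Combining Propositions \ref{p:struct} and \ref{p:fpr}, we see that
\begin{equation}\label{e:kG}
\kappa(G) \leqs C^n|V| \quad \text{for all $G \leqs \GL(V)$ with $O_p(G)=1$.}
\end{equation}

\section{Imprimitive modules}\label{s:imp}

We now turn to Theorem \ref{t:large}. The two parts can be treated together in this section, so we write $\hat{G} = G$ in part (i) and $\hat{G} = GV$ in part (ii), and similarly for other linear groups. Note that complete reducibility, and the hypothesis in (ii), pass to the group induced by a normal subgroup on an invariant subspace.

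\begin{prop}\label{p:imp}
There is an absolute constant $q_1$ with the following property. Suppose $q \geqs q_1$ and the conclusions of Theorem \ref{t:large} hold over $\F_q$ in all dimensions less than $n$. Then they hold for the reducible and the imprimitive groups in dimension $n$.
\end{prop}

We first consider a single cycle of summands. In the next two lemmas,
\[
U = W_1 \oplus \cdots \oplus W_{\ell}, \qquad \ell \geqs 2, \qquad w = \dim_{\F_q} W_1,
\]
the group $B \leqs \GL(U)$ is completely reducible and fixes each $W_i$, and $h \in \GL(U)$ normalises $B$ and permutes the $W_i$ in an $\ell$-cycle. Let $N \leqs B$ be given by Proposition \ref{p:struct} with $X = \la B,h \ra$, and put $A = Z(N)$. For $x \in Bh$, the group $C_A(x)$ acts faithfully on $W_1$, since it commutes with $x$.

\begin{lem}\label{l:cyc1}
We have $k_h(B) \leqs C^{\ell w}|W_1|$.
\end{lem}

\begin{proof}
By Lemma \ref{l:twist}(ii), it suffices to bound $k_x(N)$ for $x \in Bh$. Let $E_1, \ldots, E_a$ represent the orbits of $\la x \ra$ on the components of $N$, with simple quotients $T_1, \ldots, T_a$. After conjugating by suitable powers of $x$, we may assume each $E_j$ acts nontrivially on $W_1$. An $x$-invariant class of $N/A$ is determined by its projections to $T_1, \ldots, T_a$, so
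\[
k_x(N) \leqs |C_A(x)| \prod_{j=1}^{a} k(T_j).
\]
Let $M$ be the group induced on $W_1$ by $C_A(x)E_1 \cdots E_a$. This product is subnormal in $B$, so $M$ is completely reducible. Moreover, $C_A(x)$ embeds in $Z(M)$ and $M/Z(M) \cong T_1 \times \cdots \times T_a$. Hence $k_x(N) \leqs \kappa(M) \leqs C^w|W_1|$ by \eqref{e:kG}.
\end{proof}

\begin{lem}\label{l:cyc2}
If $B$ has no composition factor in $\Lie$, then $k_h(BU) \leqs C^{\ell w}|W_1|$.
\end{lem}

\begin{proof}
Here $N=A$, and it suffices to bound $k_x(AU)$ for $x \in Bh$. By Lemma \ref{l:twist}(ii), this is at most $\sum_y |C_U(y)|$, where $y$ runs over representatives of the $A$-classes in $Ax$. These classes are the cosets of $[A,x]$ contained in $Ax$.

Put $S = C_A(x)$. Since $|S|\,|[A,x]| = |A|$, we have $|A:S[A,x]| = |S \cap [A,x]|$. Now $x$ permutes the distinct characters of $A$ occurring in $U \otimes K$, say in cycles of lengths $e_1, e_2, \ldots$. Suppose $a \in S \cap [A,x]$. The characters in the $i$-th cycle take a common value at $a$, and their product is trivial on $[A,x]$. So this value is an $e_i$-th root of unity. As these values determine $a$, we get
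\[
|A:S[A,x]| \leqs \prod_i e_i \leqs 2^{\ell w}.
\]
It therefore suffices to bound $\sum_{a \in S}|C_U(ay)|$ for a fixed element $y \in Ax$.

Projection onto $W_1$ identifies $C_U(ay)$ with $C_{W_1}(a^{\ell}y^{\ell})$. Let $z$ be the semisimple part of the restriction of $y^{\ell}$ to $W_1$. Then $z$ commutes with the restriction of $S$, and together they generate an abelian $p'$-subgroup of $\GL(W_1)$. Since $S$ has rank at most $w$, the map $a \mapsto a^{\ell}$ on $S$ has kernel of order at most $\ell^w$. By Lemma \ref{l:ab},
\[
\sum_{a \in S}|C_U(ay)| \leqs \sum_{a \in S}|C_{W_1}(a^{\ell}z)| \leqs \ell^w 2^w|W_1| \leqs 2^{2\ell w}|W_1|. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:imp}]
First assume $V = V_1 \oplus V_2$, where both summands are nonzero and $G$-invariant. Let $M = C_G(V_1)$, viewed as a subgroup of $\GL(V_2)$, and view $G/M$ as a subgroup of $\GL(V_1)$. Then $\hat{M} \normeq \hat{G}$ with quotient $\widehat{G/M}$, so $k(\hat{G}) \leqs |V_1||V_2| = |V|$.

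Now assume $G$ is irreducible and imprimitive. Choose a system of imprimitivity $V = W_1 \oplus \cdots \oplus W_t$ on which $G$ induces a primitive permutation group $P$ of degree $t \geqs 2$. Let $B$ be the kernel of this action and set $w = \dim W_1$. Since $B$ is reducible, we have $k(\hat{B}) \leqs |V|$.

Suppose $h \in G$ moves exactly $s \geqs 2$ of the $W_i$. Let $U_1, \ldots, U_a$ be the sums of the $W_i$ over the orbits of $\la h \ra$. Let $B_j = C_B(U_1 + \cdots + U_{j-1})$, and let $B^{(j)} = B_j/B_{j+1}$ be the group that $B_j$ induces on $U_j$. The groups $B_j$ in part (i), or $B_j(U_j + \cdots + U_a)$ in part (ii), form an $h$-invariant normal series of $\hat{B}$ with factors $\widehat{B^{(j)}}$. Translations induce inner automorphisms on these factors, so Lemma \ref{l:twist} gives
\[
k_h(\hat{B}) \leqs \prod_{j=1}^{a} \max_{x \in Bh} k_x\big(\widehat{B^{(j)}}\big).
\]
If $U_j$ is a single summand $W_i$, then the $j$-th term is at most $|U_j|$ by hypothesis. Otherwise it is at most $C^{\dim U_j}|U_j|^{1/2}$ by Lemma \ref{l:cyc1} or \ref{l:cyc2}. Hence
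\[
k_h(\hat{B}) \leqs |V|\,(Cq^{-1/2})^{sw} \leqs |V|\,(Cq^{-1/2})^{s}
\]
if $q$ is large. By Lemmas \ref{l:twist}(iii) and \ref{l:perm}(ii), we conclude that
\[
\frac{k(\hat{G})}{|V|} \leqs \frac{1}{2} + \frac{3}{2}\sum_{s \geqs 2} (Cq^{-1/2})^{s}.
\]
The constant $C$ does not depend on $n$, so the right-hand side is at most $1$ for all $q$ exceeding an absolute constant.
\end{proof}

\section{Primitive modules}\label{s:prim}

Throughout this section $G \leqs \GL(V)$ is irreducible and primitive. We will prove the following.

\begin{prop}\label{p:prim}
There is an absolute constant $q_2$ such that the conclusions of Theorem \ref{t:large} hold for $G$ if $q \geqs q_2$.
\end{prop}

Among the subfields of ${\rm End}_{\F_q}(V)$ that contain $\F_q$ and are normalised by $G$, choose a maximal one, $\F_Q$. Write $V = \F_Q^d$, $L = C_G(\F_Q)$ and $Z = Z(L)$. Then $G \leqs {\rm \Gamma L}_d(Q)$, the group $L$ is $G \cap \GL_d(Q)$, and $G/L$ is cyclic of order at most $n$.

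Let $M$ be a characteristic subgroup of $L$. The $\F_Q$-algebra spanned by $M$ is semisimple and is normalised by $G$. Its centre is a field since $G$ is primitive, and this field is $\F_Q$ by maximality. So the algebra is a full matrix algebra over $\F_Q$. It follows that $L \leqs \GL_d(K)$ is weakly primitive and $Z \leqs \F_Q^{\times}$. Taking $M = E(L)$, we also see that the modules $U_j$ of Lemma \ref{l:wp} can be realised over $\F_Q$.

An element $x \in G \setminus L$ induces a nontrivial automorphism of $\F_Q$. We write $\F_{Q_0}$ for its fixed field, so $Q_0 \leqs Q^{1/2}$ and $|C_V(x)| \leqs Q_0^d$.

\subsection{The class number of $G$}

\begin{lem}\label{l:nonnat}
If $L$ does not contain $\SL_d(Q)$, then $k(G) \leqs C^n|V|^{3/4}$.
\end{lem}

\begin{proof}
Note that $d \geqs 2$. Let $E_1, \ldots, E_a$ be the components of $L$ with $T_j \in \Lie$, where $T_j$ has rank $r_j$ and is defined over a field of order $Q^{s_j}$. By Lemmas \ref{l:tori} and \ref{l:wp}(iii),
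\[
k(G) \leqs n \cdot \kappa(L/D(L)) \cdot \kappa(D(L)) \leqs C^n Q^{\rho}, \qquad \rho = 1+\sum_{j=1}^{a} r_js_j.
\]
We must show that $\rho \leqs 3d/4$. Lemma \ref{l:mod}(ii) gives $d_j \geqs (r_j+1)^{\lceil s_j \rceil} \geqs 1+r_js_j$. We will use the elementary inequality
\begin{equation}\label{e:34}
1+\sum_{i=1}^{u}(z_i-1) \leqs \frac{3}{4}\prod_{i=1}^{u}z_i \qquad (u \geqs 2,\; z_i \geqs 2).
\end{equation}

If $a=0$, or if $a=1$ and $d_1<d$, then $\rho \leqs d/2$. If $a \geqs 2$, then we apply \eqref{e:34} with $z_j = d_j$. So assume $a=1$ and $d_1=d$. If $s_1>1$, then we apply \eqref{e:34} with $u = \lceil s_1 \rceil$ and $z_i = r_1+1$. If $s_1 \leqs 1$, then $\rho \leqs r_1+1$, and by Lemma \ref{l:mod}(i) we may assume that $E_1$ is $\SL_d(Q^{s_1})$ or ${\rm SU}_d(Q^{s_1})$, acting naturally. The traces of its elements lie in $\F_Q$, and they generate a field of order $Q^{s_1}$ or $Q^{2s_1}$, respectively. Since $E_1 \neq \SL_d(Q)$, we deduce that $s_1 \leqs 1/2$. Thus $\rho \leqs (d+1)/2 \leqs 3d/4$.
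\end{proof}

\begin{lem}\label{l:nat}
If $L$ contains $\SL_d(Q)$ and $q$ is sufficiently large, then $k(G) \leqs |V|$.
\end{lem}

\begin{proof}
We first show that $k(L) \leqs Q^d$, which is clear if $d=1$. For $d \geqs 2$, we have
\[
k(\GL_d(Q)) \leqs Q^d, \qquad k(\SL_d(Q)) \leqs Q^{d-1}+68Q^{d-2}
\]
by \cite[Section 3 and Theorem 1.1]{FG}. If $L \neq \GL_d(Q)$, then $|L:\SL_d(Q)| \leqs Q/2$, and so $k(L) \leqs Q^d$ once $Q \geqs 68$.

Now let $x \in G \setminus L$. The characteristic polynomial of an $x$-invariant class of $L$ has coefficients in $\F_{Q_0}$. At most $2^d$ classes of $\GL_d(Q)$ have a given characteristic polynomial, and each of them contains at most $d$ classes of $L$. Therefore $k_x(L) \leqs 4^d|V|^{1/2}$. If $G \neq L$, then Lemma \ref{l:twist}(iii) gives
\[
k(G) \leqs \frac{1}{2}|V| + \frac{3}{2}n4^n|V|^{1/2},
\]
which is at most $|V|$ for large $q$.
\end{proof}

Since $C^n|V|^{3/4} \leqs |V|$ for $q \geqs C^4$, these two lemmas give the conclusion in part (i) of Theorem \ref{t:large}.

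\subsection{The class number of $GV$}

For the rest of the section, assume $G$ has no composition factor in $\Lie$. Then $D(L)=Z$, so $\kappa(L/Z) \leqs C^d$. For $x \in L$, let $\nu(x)$ be the codimension of a largest eigenspace of $x$ on $K^d$. This depends only on the class of $Zx$ in $L/Z$, and it is zero if and only if $x \in Z$.

\begin{lem}\label{l:count}
For each $s \geqs 1$, at most $C^s$ classes of $L/Z$ satisfy $\nu = s$.
\end{lem}

\begin{proof}
We may assume $d \geqs 2$. Let $\delta(g)$ be the codimension of the fixed space of $g$, so $\nu(g) \leqs \delta(g)$ and $\delta([x,y]) \leqs 2\nu(x)$ for all $x,y \in L$. A component fixes no nonzero vector. So if it is generated by $a$ conjugates of $g$, then $d \leqs a\delta(g)$.

We start with some lower bounds on $\nu(x)$. If $x$ does not centralise $F(L)$, then $\nu(x) \geqs d/4$ by Lemma \ref{l:wp}(i).

Next suppose $x$ does not centralise $E_j$. If $x$ normalises $E_j$, then some commutator $[x,y]$ with $y \in E_j$ is a noncentral element of $E_j$. If it does not, then $[[x,y],y'] = [y,y']$ for all $y,y' \in E_j$. Either way, $E_j$ has a noncentral element $g$ with $\delta(g) \leqs 4\nu(x)$. Adjoining conjugates of $g$ one at a time, we see that at most $\log|T_j|$ of them generate $E_j$. Using Lemma \ref{l:cross}, or Lemma \ref{l:alt}(ii) in the alternating case, we obtain
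\begin{equation}\label{e:nu}
\nu(x) \geqs \left\{\begin{array}{ll}
\e d/m_j & \mbox{if $E_j$ is alternating,} \\
\e d/\log^2 d_j & \mbox{otherwise.}
\end{array}\right.
\end{equation}

If $L$ has no alternating component, then put $m=0$ and $Y = Z$. Otherwise, let $E_1$ be an alternating component for which $m = m_1$ is maximal, and let $Y$ be the subgroup of $L$ centralising $F(L)$ and every $E_j$ with $j \geqs 2$. Note that in this case $d \geqs (m-2)d_j$ for $j \geqs 2$. In particular, any other alternating component satisfies
\[
(m_j-2)^2 \leqs (m-2)(m_j-2) \leqs d.
\]
The lower bounds above now show that
\[
\nu(x) \geqs \e(m+\sqrt{d}) \quad \text{for all $x \in L \setminus Y$.}
\]
There are at most $\log d$ components, and at most two alternating components have $m_j-2>d^{1/3}$. So the degrees $m_j$ of the alternating components other than $E_1$ have sum at most $C\sqrt{d}$, and Lemma \ref{l:wp}(iii) gives $k(L/Z) \leqs C^{m+\sqrt{d}}$. Hence the lemma holds if some $x \in L \setminus Y$ has $\nu(x)=s$.

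We may therefore assume that every $x$ with $\nu(x)=s$ lies in $Y$, and that $m>0$. Here $Y/Z = A_m$ or $S_m$. Suppose the image of such an element $x$ moves $u$ points. By Lemma \ref{l:alt}, $E_1$ is generated by at most $Cm/u$ conjugates of a commutator $[x,y]$ with $y \in E_1$. Thus $m-2 \leqs d \leqs Cms/u$, and so $u \leqs Cs$. The result follows, since $Y/Z$ has at most $2^{u+1}$ classes of elements moving $u$ points.
\end{proof}

\begin{lem}\label{l:lin}
If $q$ is sufficiently large, then $k(LV) \leqs |V|$.
\end{lem}

\begin{proof}
The group $Z$ acts semiregularly on the nonzero vectors, so
\[
k(ZV) = |Z| + \frac{|V|-1}{|Z|} \leqs |V|.
\]
We may thus assume $L \neq Z$. Let $x \in L$ with $\nu(x) = s \geqs 1$. The spaces $C_V(\lambda x)$ with $\lambda \in Z$ are independent, and each has dimension at most $d-s$ over $\F_Q$. Since $Q^i/i$ is nondecreasing for $i \geqs 1$, and $d \leqs (s+1)(d-s)$, Lemma \ref{l:twist}(ii) gives
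\[
k_x(ZV) \leqs \sum_{\lambda \in Z}|C_V(\lambda x)| \leqs Q + \frac{d}{d-s}\,Q^{d-s} \leqs (s+2)Q^{d-s}.
\]
By Lemmas \ref{l:twist}(iii) and \ref{l:count}, it follows that
\[
\frac{k(LV)}{|V|} \leqs \frac{1}{2} + \frac{3}{2}\sum_{s \geqs 1}(s+2)(C/Q)^s,
\]
which is at most $1$ for large $q$.
\end{proof}

\begin{lem}\label{l:semi}
If $q$ is sufficiently large, then $k(GV) \leqs |V|$.
\end{lem}

\begin{proof}
By Lemma \ref{l:lin} we may assume $G \neq L$. We claim that $k_x(ZV) \leqs 2|V|^{3/4}$ for all $x \in G \setminus L$. There are $|C_Z(x)| \leqs Q_0$ classes of $Z$ in $Zx$, so $k_x(ZV) \leqs Q_0^{d+1}$. This proves the claim if $d \geqs 2$.

If $d=1$, then the nonidentity classes of $ZV$ correspond to the nonidentity elements of $Z$ and the cosets of $Z$ in $\F_Q^{\times}$. The field automorphism induced by $x$ fixes at most $Q_0-1$ elements of any section of the cyclic group $\F_Q^{\times}$. Since $x$ acts on the cosets as this automorphism followed by a translation, we get $k_x(ZV) \leqs 2Q_0$. This justifies the claim.

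Lemma \ref{l:twist}(ii) now gives $k_x(LV) \leqs C^d|V|^{3/4}$. By Lemmas \ref{l:twist}(iii) and \ref{l:lin},
\[
k(GV) \leqs \frac{1}{2}|V| + \frac{3}{2}nC^n|V|^{3/4},
\]
and this is at most $|V|$ for large $q$.
\end{proof}

The lower bounds required of $q$ in Lemmas \ref{l:nat}, \ref{l:lin} and \ref{l:semi} are absolute, so Proposition \ref{p:prim} is proved.

\section{Proofs of the main results}\label{s:main}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $X$ be an extension of $V$ by $G$. By Proposition \ref{p:struct}, $G$ has a normal subgroup $N$ of reductive type with $k(G/N) \leqs C^n$. Let $Y$ be the preimage of $N$ in $X$, and let $x_1, \ldots, x_a$ represent the classes of $N$. Then Lemma \ref{l:twist}(ii) and Proposition \ref{p:fpr} give
\[
k(X) \leqs k(G/N)\,k(Y) \leqs k(G/N)\,|V|\sum_{i=1}^{a}\fpr(x_i) \leqs c^n|V|
\]
for an absolute constant $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:large}]
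Set $q_0 = \max\{q_1,q_2\}$ and use induction on $n$. The reducible and imprimitive groups are covered by Proposition \ref{p:imp}. The primitive groups, which include all the groups with $n=1$, are covered by Proposition \ref{p:prim}.
\end{proof}

Corollary \ref{c:aff} is immediate from Theorem \ref{t:main}, since $c^n = N^{\log c/\log p}$.

\begin{proof}[Proof of Corollary \ref{c:brauer}]
Put $P = O_p(X)$, $V = P/\Phi(P)$ and $G = X/P$, so that $\dim_{\F_p} V \leqs n$ and $O_p(G)=1$. A $p'$-element of $X$ that centralises $V$ also centralises $P$, so it is trivial. Hence $C_X(V)$ is a normal $p$-subgroup of $X$, and $G$ acts faithfully on $V$. Since $O_p(G)=1$, it also acts faithfully on the direct sum of the composition factors of $V$. Finally, $P$ lies in the kernel of every irreducible representation of $X$ in characteristic $p$, so $X$ has at most $k(G)$ irreducible Brauer characters. Now apply Theorems \ref{t:main} and \ref{t:large}(i).
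\end{proof}

\end{document}
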